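\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cR}{\mathcal{R}}

\title[Shock layers with temperature-dependent viscosity]
{Stability of gas shock layers at every Mach number
with temperature-dependent viscosity and heat conduction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
In a dilute gas the viscosity and the heat conductivity grow with temperature,
and across a strong shock they change by an arbitrarily large factor. We prove
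one-dimensional spectral and nonlinear stability of the Navier--Stokes shock
layers of such a gas at every Mach number. The viscosity may be any function
$\mu(T)$ with $0\le T\mu_T/\mu\le1$, which includes the whole range from hard
spheres to Maxwell molecules. The adiabatic index lies in $(1,5/3]$, and the
Prandtl number lies in an explicit interval containing the values for the noble
gases and for air. For these transport laws the strong-shock limit of the
eigenvalue problem is singular, and we do not pass to it. We use instead an exact
zero mode to reduce the problem to a convection--diffusion system without
potential, for which we give one explicit energy that works for all amplitudes
and all admissible viscosity laws. The proof uses no numerical computation of
profiles or Evans functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

In Lagrangian coordinates, a viscous, heat-conducting ideal gas obeys
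\begin{equation}\label{NS}
v_t-u_x=0,\qquad u_t+\sigma_x=0,\qquad E_t+(\sigma u)_x=Q_x,
\end{equation}
where $v$ is the specific volume, $u$ the velocity, $T$ the temperature, and
\begin{equation}\label{laws}
E=e+\frac{u^2}2,\quad e=c_vT,\quad
\sigma=\frac{RT-\mu(T)u_x}{v},\quad Q=\frac{\kappa(T)T_x}{v}.
\end{equation}
Here $\mu$ is the longitudinal viscosity and $\kappa$ the heat conductivity. We
write $c_p=c_v+R$ and $\gamma=c_p/c_v$. Every shock of the Euler equations is
resolved by a traveling wave of \eqref{NS}, its \emph{shock layer} \cite{Gi}.
The problem is to decide whether this wave is stable. By the work of Mascia and
Zumbrun \cite{MZ1,MZ2}, it is enough to study the eigenvalue equations.

Weak shock layers are stable, by energy estimates going back to
\cite{MN,KM,Go}; see also \cite{HuZ}. For the isentropic equations the
restriction on amplitude has been removed. This was done by asymptotic and
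numerical methods in \cite{HLaZ}, and analytically in \cite{MW,VY,HH}, where the
last paper allows general pressure and viscosity laws.

For the full system, Humpherys, Lyng, and Zumbrun \cite{HLyZ1} showed that, with
constant $\mu$ and $\kappa$, the limit of infinite Mach number is a regular
perturbation. This made the family of all shocks compact, and they found
stability throughout it by computing the Evans function. They later carried out
the corresponding computation in several dimensions \cite{HLyZ2}. Humpherys
\cite{H} has recently proved that the limiting one-dimensional Evans function
does not vanish. This gives stability of all sufficiently strong shocks, again
for constant $\mu$ and $\kappa$.

Constant coefficients are least realistic for strong shocks. The temperature
ratio across the layer grows like the square of the Mach number, and kinetic
theory gives $\mu,\kappa\sim T^q$ with $1/2\le q\le1$ \cite{CC}. This case is
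taken up in \cite[Appendix F]{HLyZ1}. It is shown there that the limiting
profile ends at a finite point, and that the coefficients of the eigenvalue
equations no longer converge uniformly to their upstream limits. The compactness
argument is therefore lost. A preliminary computation for one gas indicated
stability, and the analysis was left open. We know of no subsequent proof of
stability for strong shocks with such coefficients.

The purpose of this paper is to solve that problem for the common gases. We
assume that $\mu$ and $\kappa$ are smooth and positive, and that the following
hold on the range of temperatures of the layer.

\smallskip
\noindent
(H1) $1<\gamma\le5/3$.

\noindent
(H2) The exponent $q(T):=T\mu_T/\mu$ satisfies $0\le q\le1$.

\noindent
(H3) The ratio $\kappa/\mu$ is constant, or more generally nonincreasing in $T$,
and
\[
c_p\le \kappa/\mu\le c_p+R/2 .
\]

\noindent
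Under Stokes' hypothesis, (H3) allows the Prandtl numbers
$5/8\le{\rm Pr}\le3/4$ for a monatomic gas and $21/32\le{\rm Pr}\le3/4$ for a
diatomic gas; see Appendix \ref{app}.

\begin{theorem}\label{main}
Assume {\rm (H1)--(H3)}. Then every shock layer of \eqref{NS}, whatever its Mach
number, is strongly spectrally stable:

\noindent
{\rm (D1)} the linearized operator has no $L^2$ eigenvalue $\lambda\ne0$ with
$\Rea\lambda\ge0$;

\noindent
{\rm (D2)} the profile is a transverse connection of the traveling-wave ODE;

\noindent
{\rm (D3)} the Lopatinski determinant of the associated Euler shock is nonzero.
\end{theorem}

The main theorem of \cite{MZ2} states that a Lax shock profile satisfying
(D1)--(D3), of any amplitude, is nonlinearly orbitally stable from
$L^1\cap H^3$ to $L^p$, $2\le p\le\infty$. It applies to a class of symmetric
hyperbolic--parabolic systems that includes \eqref{NS}. We therefore obtain the
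following.

\begin{corollary}\label{nonlin}
Assume {\rm (H1)--(H3)}, and let $\hat{\mathbf U}(x-st)$ be a shock layer,
$\mathbf U=(v,u,E)$. There are constants $\eps_0,C>0$, depending on the layer,
with the following property. If
$N:=\|\mathbf U_0-\hat{\mathbf U}\|_{L^1\cap H^3}\le\eps_0$, then the solution
of \eqref{NS} with data $\mathbf U_0$ is global, and there is a shift
$\delta(t)$ with $|\delta(t)|\le CN$ such that
\[
\|\mathbf U(\cdot,t)-\hat{\mathbf U}(\cdot-st-\delta(t))\|_{L^p}
\le CN(1+t)^{-\frac12(1-\frac1p)},\qquad 2\le p\le\infty .
\]
\end{corollary}

\subsection{Discussion and open problems}

The proof is a weighted energy estimate in integrated variables, in the
tradition of \cite{MN,KM,Go}. The closest earlier argument is that of \cite{H},
which treats the limiting profile with constant coefficients. Three devices used
below appear there in that setting: a change of thermal variable that removes
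the coupling to the specific volume, division of the velocity perturbation by
the translation mode, and an invariant interval for the slope of the profile.

A variable viscosity creates a new feedback. A perturbation of the temperature
changes the viscous stress, which in turn changes the viscous heating. At the
cold foot of a strong shock this feedback has relative size one, so it cannot be
treated as a small correction. We handle it in three steps.

First, the system has an explicit zero mode at every Mach number and for every
viscosity law, coming from time translation of the momentum and energy
potentials. Factoring it out performs both of the above changes of variable at
once and removes all zeroth-order terms. The viscosity law then enters the
energy identity only through the value of $q$ at each point, and only affinely.

Second, we weight the thermal equation by $\sigma/(e(Q+\sigma^2))$. This is the
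entropy weight at the two endstates, but it is very different from the entropy
weight in the foot of a strong shock. With this choice the remaining
coefficients factor.

Third, we integrate a fixed multiple of the new feedback term by parts, and
absorb the rest with a Hardy inequality. The outcome is one algebraic
inequality in a few dimensionless variables, in which neither the Mach number
nor the function $\mu$ appears.

The theorem has definite limits. It concerns one-dimensional perturbations; the
multidimensional stability of these layers, for which \cite{HLyZ2} gives
numerical evidence when the coefficients are constant, is not proved here. The
interval in (H3) is what our weights allow, and we do not claim that it is
sharp. In particular, for constant coefficients and sufficiently strong shocks,
\cite{H} covers a wider range of $\gamma$ and $\kappa/\mu$. It would be of
interest to treat gases with large bulk viscosity, temperature-dependent
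specific heats, and the Coulomb exponent $q=5/2$.

\subsection{Plan of the paper}
Section \ref{prelim} normalizes the equations and collects the inequalities
satisfied by the profile. In Section \ref{eigen} we reduce the eigenvalue
equations and derive the energy identity. In Section \ref{weights} we choose the
weights and put the identity in dimensionless form. Section \ref{positivity},
the technical core, proves that this form is positive, and Section \ref{proof}
completes the proof of Theorem \ref{main}. Appendix \ref{app} compares the
hypotheses with physical data.

\section{Preliminaries}\label{prelim}

\subsection{Rescaled equations}
Replacing $T$ by $RT$, we take $R=1$. By reflection we may assume that the shock
has speed $s<0$. Replacing $(x,v,\mu,\kappa)$ by
$(x/|s|,\,|s|v,\,\mu/|s|,\,\kappa/|s|)$, we take $s=-1$. These changes preserve
(H1)--(H3). In the frame of the shock the equations become
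\begin{equation}\label{moving}
v_t+v_x-u_x=0,\qquad u_t+u_x+\sigma_x=0,\qquad E_t+E_x+(\sigma u)_x=Q_x .
\end{equation}
Set
\[
c:=c_v,\qquad \Gamma:=\frac1c=\gamma-1,\qquad k:=\frac\kappa\mu,\qquad
\nu:=\frac kc,\qquad r_*:=k-c .
\]
Our $\nu$ is the ratio called $\nu/\mu$ in \cite{HLyZ1}. By (H1) and (H3),
\begin{equation}\label{range}
\Gamma\le\tfrac23,\qquad 1\le r_*\le\tfrac32,\qquad 1<\nu=1+\Gamma r_*\le2 .
\end{equation}

\subsection{Profile equations}
From now on $v,T,e,\sigma,Q$ denote the profile, and $\mu,q,\nu$ are evaluated
along it. By Galilean invariance we may take $u=v$. Integrating \eqref{moving}
once gives
\begin{equation}\label{integrals}
\sigma+v={\rm const},\qquad Q=e-\tfrac12\sigma^2-C_0,\qquad
C_0:=e_--\tfrac12\sigma_-^2 .
\end{equation}
The upstream state is supersonic, that is, $\gamma\sigma_-<v_-$. Since
$e_-=c\,v_-\sigma_-$, it follows that $C_0>0$.

As in \cite[Appendix F]{HLyZ1}, we introduce the variable $y$ by $dx=\mu\,dy$.
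A prime always denotes $d/dy$. With $A:=v\sigma-T$, the profile satisfies
\begin{equation}\label{profile}
\begin{gathered}
v'=-A,\qquad \sigma'=A,\qquad \nu e'=vQ,\\
A'=(v-\sigma)A-\Gamma e',\qquad Q'=e'-\sigma A .
\end{gathered}
\end{equation}
We use the following facts from \cite{Gi}. In the $(v,T)$-plane the upstream
state is an unstable node and the downstream state is a saddle. They are joined
by a unique orbit, which converges exponentially to both. Along it $v'<0$ and
$T'>0$, that is,
\[
A>0,\qquad Q>0 .
\]
In particular $\sigma\ge\sigma_->0$.

\begin{lemma}\label{slope}
The ratio $r:=Q/A$ satisfies $1\le r\le r_*$ along the profile.
\end{lemma}

\begin{proof}
By \eqref{profile},
\[
r'=\sigma(r-1)+\frac vk\,r(r-r_*).
\]
If $r(y_0)<1$, then $r'\le\sigma_-(r-1)$ for $y\ge y_0$. So $r$ reaches zero at
a finite $y$, contradicting $Q>0$.

Suppose that $r(y_0)>r_*(y_0)$. Since $T$ increases, $r_*$ is nonincreasing in
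$y$ by (H3). Hence $r'\ge c_1r(r-r_*(y_0))$ for $y\ge y_0$, with $c_1>0$. So $r$
blows up at a finite $y$, contradicting $A>0$.
\end{proof}

\subsection{Dimensionless variables}
We describe a point of the profile by
\[
\zeta:=\frac A{v\sigma},\qquad z:=\frac\sigma v,\qquad
\eta:=\frac Qe,\qquad \xi:=\frac{\sigma^2}e .
\]
Thus $\zeta$ is the viscous fraction of the stress. We abbreviate
\begin{equation}\label{abbrev}
\begin{gathered}
\alpha:=\nu\zeta,\qquad d:=1-\alpha,\qquad g:=\eta/\alpha,\qquad
B:=\nu-g(\nu-\alpha),\\
w:=\eta+\xi,\qquad \theta:=\eta/w,\qquad D:=\theta d,\qquad s:=\eta/\sqrt w .
\end{gathered}
\end{equation}
(The shock speed will not appear again.)

\begin{lemma}\label{region}
At every point of the profile, $0<\zeta<1$, the numbers $z,\eta,\xi$ are
positive, and
\begin{gather}
\eta+\tfrac12\xi\le1,\label{K1}\\
\tfrac23(\nu-1)\le g(\nu-\alpha)\le\nu-1,\label{K2}\\
\xi\le\nu zg\le\tfrac32\xi .\label{K3}
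\end{gather}
Consequently,
\begin{equation}\label{K4}
\begin{gathered}
g\le1,\qquad \max\{1,\alpha\}\le B\le\nu,\qquad B-\eta=\nu(1-g),\\
w\le2-\eta,\qquad w\le g(\alpha+\nu z).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We have $T=v\sigma(1-\zeta)>0$, and \eqref{K1} follows from \eqref{integrals}
and $C_0>0$. The definitions give $g(\nu-\alpha)=\Gamma r$ and $\nu zg=r\xi$.
So \eqref{K2} and \eqref{K3} follow from Lemma \ref{slope} and \eqref{range}.

The bound $g\le1$ follows from \eqref{K2} if $\alpha\le1$, and from $\eta\le1$
if $\alpha\ge1$. Next, $B\ge1$ by \eqref{K2}, and
$B-\alpha=(1-g)(\nu-\alpha)\ge0$. The rest of \eqref{K4} is immediate.
\end{proof}

\section{The eigenvalue equations}\label{eigen}

\subsection{Integrated equations}
Suppose that $\lambda\ne0$, $\Rea\lambda\ge0$, is an eigenvalue of the
linearization of \eqref{moving}, with eigenfunction
$(\delta v,\delta u,\delta E)$. For such $\lambda$ the limiting coefficient
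matrices of the eigenvalue ODE have no imaginary eigenvalues \cite{MZ1}. The
eigenfunction and its derivatives therefore decay exponentially at $\pm\infty$.
Since the equations are in conservation form and $\lambda\neq0$, the
eigenfunction has integral zero. Its antiderivative $(V,U,\mathcal E)$ in $x$
then also decays exponentially.

Put $H:=\mathcal E-vU$, so that $H_x=c\,\delta T-v_xU$. Integrate the linearized
equations, and subtract $u=v$ times the second from the third. This gives
\[
\lambda V+V_x=U_x,\qquad \lambda U+U_x+\delta\sigma=0,\qquad
\lambda H+c\,\delta T+\sigma U_x=\delta Q,
\]
where, by \eqref{laws},
\[
v\,\delta\sigma=(1-\mu_Tv_x)\delta T-\mu U_{xx}-\sigma V_x,\qquad
v\,\delta Q=(\kappa\,\delta T)_x-QV_x .
\]
We eliminate $V_x=U_x-\lambda V$, pass to the variable $y$, and set
\[
\Theta:=\mu c\,\delta T,\qquad n:=q\,\frac{e'}e,\qquad G:=q\,\frac Ae .
\]
Using $\mu^2U_{xx}=U''-nU'$ and $\mu_Tv_x=-qA/T$, we obtain
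\begin{align}
(U-V)'&=\lambda\mu V,\qquad H'=\Theta+AU,\label{e1}\\
U''&=\lambda\mu(vU+\sigma V)+(v-\sigma+n)U'+(\Gamma+G)\Theta,\label{e2}\\
(\nu\Theta)'&=\lambda\mu(vH-QV)+v\Theta+(v\sigma+Q)U'.\label{e3}
\end{align}

\subsection{Factoring out the zero mode}
For $\lambda=0$, equations \eqref{e1}--\eqref{e3} have the solution
\begin{equation}\label{zeromode}
V=U=\sigma,\qquad H=-Q,\qquad \Theta=-e'.
\end{equation}
This is checked from \eqref{profile}; the terms containing $q$ cancel because
$nA=Ge'$. Up to sign, the $U$ and $H$ components come from time translation: the
potentials of $u$ and $E$ in \eqref{NS} have time derivatives $-\sigma$ and
$Q-\sigma u$. Accordingly we write
\[
U=\sigma\phi,\qquad H=Y-Q\phi,\qquad \Theta=\tau-e'\phi,
\]
and set $\psi:=\sigma\phi'$ and $j:=Q/\sigma$. Note that
\begin{equation}\label{jprime}
(\sigma+j)'=(e'-jA)/\sigma .
\end{equation}

\begin{lemma}\label{reduced}
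We have $Y'=\tau+j\psi$, and
\begin{align}
\psi'&=\lambda\mu\sigma(v\phi+V)+\Big(\frac T\sigma-\sigma+n\Big)\psi
+(\Gamma+G)\tau,\label{r1}\\
(\nu\tau+j\psi)'&=\lambda\mu vY+\big(v+j(\Gamma+G)\big)\tau
+\Big(v\sigma+vj+\frac{jT}\sigma+jn+j'\Big)\psi .\label{r2}
\end{align}
\end{lemma}

\begin{proof}
Substitute into \eqref{e1}--\eqref{e3}. Because \eqref{zeromode} is a solution,
all terms in undifferentiated $\phi$ cancel, except those multiplied by
$\lambda$. Equation \eqref{e1} gives $Y'=\tau+j\psi$. Equation \eqref{e2} gives
\eqref{r1}, since $v-A/\sigma=T/\sigma$. Equation \eqref{e3} gives, using
$\nu e'=vQ$,
\[
(\nu\tau)'=\lambda\mu\big(vY-Q(v\phi+V)\big)+v\tau+(v\sigma+Q+vj)\psi .
\]
Adding $j$ times \eqref{r1} eliminates $v\phi+V$ and gives \eqref{r2}.
\end{proof}

\subsection{The energy identity}

\begin{lemma}\label{energy}
Let $\beta>0$ be smooth, with $\beta$ and $\beta'$ bounded. Then
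\begin{equation}\label{identity}
\Rea\lambda\int\mu\big(v\sigma|\phi|^2+|V|^2+\beta v|Y|^2\big)\,dy
+\int\cR_0\,dy=0,
\end{equation}
where
\begin{multline*}
\cR_0=\sigma|\phi'|^2+\nu\beta|Y'|^2-(\nu-1)\beta Q\Rea(\phi'\bar Y')\\
+\Rea\big[\bar\phi\,(L_{11}\phi'+L_{12}Y')+\bar Y(L_{21}\phi'+L_{22}Y')\big]
\end{multline*}
and
\begin{align*}
L_{11}&=T-\sigma^2+\sigma n-Q(\Gamma+G),\qquad L_{12}=\Gamma+G,\\
L_{21}&=\beta\sigma\Big[T+\frac{e'}\sigma+\frac{j(T-A)}\sigma+jn
-j^2(\Gamma+G)\Big]-(\nu-1)Q\beta',\\
L_{22}&=\beta\big(v+j(\Gamma+G)\big)+\nu\beta' .
\end{align*}
\end{lemma}

\begin{proof}
Multiply \eqref{r1} by $\bar\phi$ and \eqref{r2} by $\beta\bar Y$. Add, take real
parts, and integrate the left-hand sides by parts. By \eqref{e1},
\[
\lambda\mu\sigma V\bar\phi=\lambda\mu V\bar U
=\lambda\mu|V|^2+(U-V)'\,\overline{(U-V)},
\]
and the real part of the last term integrates to zero. The formulas for $L_{il}$
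follow on inserting $\tau=Y'-Q\phi'$, $\nu\tau+j\psi=\nu Y'-(\nu-1)Q\phi'$, and
\eqref{jprime}.
\end{proof}

\section{Choice of weights}\label{weights}

We take
\begin{equation}\label{choice}
\begin{gathered}
\beta:=\frac1{e(\sigma+j)}=\frac\sigma{e^2w},\qquad \Phi_{22}:=\beta v,\\
\Phi_{11}:=T-\sigma^2-\Gamma Q-\frac A2,\qquad \Phi_{12}:=\Gamma+\frac A{3e}.
\end{gathered}
\end{equation}
None of these depends on $q$. For a given shock they are bounded, together with
their derivatives. Add to $\cR_0$ the total derivative
\[
-\tfrac12\big(\Phi_{11}|\phi|^2+2\Phi_{12}\Rea(\phi\bar Y)+\Phi_{22}|Y|^2\big)'
\]
and call the result $\cR$. Then $\int\cR\,dy=\int\cR_0\,dy$. The term $A/2$
supplies the Hardy inequality for $\phi$. The term $A/(3e)$ transfers part of
the feedback $G$ from $\bar\phi Y'$ to $\bar Y\phi'$.

\begin{proposition}\label{normal}
Put $\bp=(p_1,p_2)=(\sqrt\sigma\,\phi',\sqrt\beta\,Y')$, $f_1=v\sqrt\sigma\,\phi$,
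and $f_2=v\sqrt\beta\,Y$. Then
\begin{multline}\label{form}
\cR=|p_1|^2+\nu|p_2|^2-(\nu-1)s\Rea(p_1\bar p_2)
+\Rea\big[(\bar f_1\ba+\bar f_2\bb)\cdot\bp\big]\\
+P_1|f_1|^2+P_2|f_2|^2+C\Rea(f_1\bar f_2),
\end{multline}
where
\begin{align*}
\ba&=\zeta\big(h,\ (q-\tfrac13)\sqrt w\big), & h&:=\tfrac12+qgd,\\
\bb&=\big(\sqrt w\,b_1,\ -b_2\big), & b_1&:=\frac{DM}\nu-\frac\zeta3,
\qquad b_2:=D+(1-q)\eta\zeta,\\
P_1&=\zeta\Big(\frac B{4\nu}+\Big(\frac34-\frac\Gamma2\Big)z\Big), &
M&:=1-(1-q)\eta+(\nu-1)\theta,\\
P_2&=\frac\Sigma{2\nu}, & \Sigma&:=\eta+D+\alpha z,\\
C&=-\tfrac13\zeta\sqrt w\,(1-g-z).
\end{align*}
\end{proposition}

\begin{proof}
From \eqref{profile}, \eqref{jprime}, and $g(\nu-\alpha)=\Gamma r$,
\[
\frac{e'}e=\frac{v\eta}\nu,\qquad
\frac{(\sigma+j)'}{\sigma+j}=\frac{vD}\nu,\qquad
\frac{\beta'}\beta=-\frac{v(\eta+D)}\nu,\qquad
\frac{A'}A=v\Big(\frac B\nu-z\Big).
\]
The definitions also give
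\begin{gather*}
n=\frac{qv\eta}\nu,\qquad jG=qv\eta\zeta,\qquad \Gamma j=v\eta(1-\zeta),\qquad
\frac{e'}\sigma=\frac{vj}\nu,\\
\frac{T-A}\sigma=v(1-2\zeta),\qquad \Gamma=\beta\sigma\big(T+vj(1-\zeta)\big).
\end{gather*}
Since $1/\nu-\zeta=d/\nu$, it follows that
\begin{align*}
L_{11}-\Phi_{11}&=v\sigma\zeta h,\qquad
L_{12}-\Phi_{12}=(q-\tfrac13)A/e,\\
L_{21}-\Gamma&=\beta\sigma vj\Big[(1+q\eta)\frac d\nu-\eta(1-\zeta)
+\frac{\nu-1}\nu(\eta+D)\Big]=\beta\sigma vj\,\frac{dM}\nu,\\
L_{22}-\Phi_{22}&=\beta v\big[\eta(1-\zeta)+q\eta\zeta-\eta-D\big]=-\beta v\,b_2 .
\end{align*}
By \eqref{integrals}, $\Phi_{11}=\Gamma C_0-(1-\Gamma/2)\sigma^2-A/2$. Hence
\[
-\tfrac12\Phi_{11}'=v^2\sigma P_1,\qquad
-\tfrac12\Phi_{22}'=v^2\beta P_2,\qquad
\Phi_{12}'=\frac{vA}{3e}(1-g-z),
\]
where the last formula uses $B-\eta=\nu(1-g)$. It remains to insert
\[
j\sqrt{\sigma\beta}=s=\theta\sqrt w,\qquad
A/e=v\zeta\sqrt w\,\sqrt{\sigma\beta}.\qedhere
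\]
\end{proof}

\section{Positivity}\label{positivity}

Set
\[
m:=\frac{\nu-1}2\in\big(0,\tfrac12\big],\qquad \Delta:=\nu-m^2s^2,\qquad
\Lambda:=\frac\nu\Delta .
\]
The first three terms of \eqref{form} equal $|p_1-msp_2|^2+\Delta|p_2|^2$. The
dual norm is
\[
\|\mathbf c\|^2:=|c_1|^2+\frac{|c_2+msc_1|^2}\Delta
=\frac{\nu|c_1|^2+2ms\Rea(c_1\bar c_2)+|c_2|^2}\Delta .
\]
Provided that $\Sigma>0$, define
\[
I:=\frac{\|\ba\|^2}{4P_1},\qquad J:=\frac{\|\bb\|^2}{4P_2},\qquad
K:=\frac{|C|}{2\sqrt{P_1P_2}} .
\]
Minimizing \eqref{form} over $\bp$ and using the Cauchy--Schwarz inequality
gives
\begin{equation}\label{lower}
\cR\ge(1-I-J-K)\big(P_1|f_1|^2+P_2|f_2|^2\big).
\end{equation}

\begin{proposition}\label{pos}
Under \eqref{range} and the conclusions of Lemma \ref{region}, we have
$\Sigma>0$ and $I+J+K<1$ for every $q\in[0,1]$.
\end{proposition}

Before giving the proof we describe its structure. The vectors $\ba$ and $\bb$
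are affine in $q$, and nothing else in \eqref{form} depends on $q$. So $I+J+K$
is convex in $q$, and it suffices to treat $q=0$ and $q=1$. The part of the
layer where $z$ is small is the critical one, since for larger $z$ the
potentials $P_1$ and $P_2$ grow. We also separate the cases $d\ge0$ and $d<0$;
the second occupies only a thin region. All decimals below are rounded in the
direction that preserves the inequality.

\begin{proof}
{\bf 1. Preparation.}
Since $s^2\le\eta\le1$, we have $\Delta\ge1+2m-m^2\ge1+3m/2$. Hence
\begin{equation}\label{elem}
\Lambda\le1+\frac\eta7\le\frac87,\qquad
\Big(\frac23+\frac m2\Big)^2\le\frac\Delta2,\qquad
\frac{\nu+2}{3\Delta}\le1-\frac{10m}{21}.
\end{equation}
We use several times the inequality
\begin{equation}\label{CS}
\frac{(X_1+X_2)^2}{Y_1+Y_2}\le\frac{X_1^2}{Y_1}+\frac{X_2^2}{Y_2},
\qquad Y_1,Y_2>0 .
\end{equation}
Put $S:=B+\frac53\nu z$ and $\omega:=\frac53\nu z/S\in(0,1)$. Because
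$\Gamma\le2/3$, we have $4P_1\ge\zeta S/\nu$. Because $1/2\le B/\nu\le1$,
\begin{equation}\label{omega}
\frac z{1+z}\le\omega,\qquad \frac1{1+z}\le(1-\omega)+\frac7{10}\,\omega .
\end{equation}

By \eqref{CS},
\[
\big((q-\tfrac13)\sqrt w+msh\big)^2
\le\eta\,(q-\tfrac13+mh)^2+\xi\,(q-\tfrac13)^2 .
\]
Together with $\xi\le\nu zg$ and $\Delta\ge1$, this gives
$I\le(1-\omega)I_0+\omega I_1$, where
\begin{equation}\label{Ibound}
I_0:=\frac\alpha B\Big[h^2+\frac\eta\Delta\big(q-\tfrac13+mh\big)^2\Big],
\qquad I_1:=\frac35\big(q-\tfrac13\big)^2\eta .
\end{equation}
Also
\begin{equation}\label{JK}
J=\frac\Lambda{2\Sigma}\big[\nu wb_1^2+b_2^2-2m\eta b_1b_2\big],\qquad
K^2\le\frac{2\nu\alpha w(1-g-z)^2}{9S\Sigma}.
\end{equation}
If $z>1-g$, then by $g\le1$ and \eqref{omega},
\[
\frac{(z+g-1)^2}{z(z+g)}\le\frac{z+g-1}{z+g}\le\frac z{1+z}\le\omega .
\]
Since $\nu/S=3\omega/(5z)$ and $\eta+\alpha z=\alpha(g+z)$, we conclude that
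\begin{equation}\label{Klarge}
K^2\le\frac{2w}{15}\,\frac{\eta+\alpha z}\Sigma\,\omega^2
\qquad\text{if }z>1-g .
\end{equation}

In each case below we find numbers $\bar I\ge\max\{I_0,I_1\}$, $\bar J\ge J$, and
$\bar K\ge0$, with $K\le\bar K$ whenever $z\le1-g$, such that
\begin{equation}\label{testA}
\bar I+\bar J+\bar K<1 .
\end{equation}
This settles the case $z\le1-g$. For $z>1-g$ we find in addition $J_1$ and $K_1$
with $J\le(1-\omega)\bar J+\omega J_1$ and $K\le\omega K_1$, such that
\begin{equation}\label{testB}
I_1+J_1+K_1<1 .
\end{equation}
Then $I+J+K\le(1-\omega)(\bar I+\bar J)+\omega(I_1+J_1+K_1)<1$.

\smallskip
{\bf 2. The case $d\ge0$.}
Here $0\le D\le d$, $\eta\le\alpha\le1$, and $\Sigma\ge\eta+\alpha z>0$. By
\eqref{K2} and $\nu\le2$,
\[
g\le\frac1{1+d},\qquad \nu(1-g)\le\frac43 .
\]

Suppose that $z\le1-g$, and put $X=\alpha+\nu z$. By \eqref{K4}, $w\le gX$ and
$\theta\ge\alpha/X$. Therefore
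\[
\frac{\alpha w}\Sigma\le\frac{gX^2}{gX+d}\le\frac{X^2}{X+d},\qquad
S\ge1+\nu z=X+d .
\]
Since $X/(X+d)\le\alpha+d\nu z$ and $z(1-g-z)\le(1-g)^2/4$, we obtain from
\eqref{JK}
\[
K\le\tfrac23(1-g-z)(\alpha+d\nu z)\le\tfrac23(1-g)\big(\alpha+\tfrac d3\big)
=:\bar K .
\]

Suppose that $z>1-g$. Then \eqref{Klarge} and $w\le2-\eta$ allow
$K_1:=0.517-0.129\,\eta$. Moreover $\nu z>\nu(1-g)=B-\eta\ge d$. So \eqref{K3}
gives $\theta\le3\alpha/(3\alpha+2d)\le3\alpha/2$, that is,
\begin{equation}\label{Dsmall}
D\le\tfrac32\alpha d\qquad\text{if }z>1-g .
\end{equation}

Now expand the bracket in \eqref{JK}, using $wD=\eta d$ and
$\eta D=\theta\eta d$. It equals
\begin{multline*}
D^2+\eta dD\,\frac M\nu(M-2m\theta)+\frac23\eta d\zeta(m\theta-M)
+\frac{\nu w\zeta^2}9\\
+(1-q)\Big[2\eta\zeta D\Big(1-\frac{m\eta M}\nu\Big)
+\eta^2\zeta^2\Big(1-q+\frac{2m}3\Big)\Big].
\end{multline*}
We have $0\le M-2m\theta\le1$ and $M\le\nu$. Also
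$\nu w\zeta^2\le\alpha^2g(1+z)\le\alpha\Sigma$. Thus, for $q=0$ and $q=1$,
\begin{equation}\label{Jplus}
J\le\frac\Lambda{2\Sigma}\Big[D^2+\eta dD
+(1-q)\Big(2\eta\zeta D+\frac{\nu+2}3\eta^2\zeta^2\Big)\Big]+\frac{4\alpha}{63}.
\end{equation}

\smallskip
\emph{The value $q=1$.} We have $gd\le1/2$ and $m/(\frac23+\frac m2)\le6/11$. By
\eqref{elem} and \eqref{Ibound},
\begin{align*}
I_0&\le\alpha\big(\tfrac12+gd\big)^2+\frac{\alpha\eta}2(1+1.24\,gd)\\
&=\frac\alpha4+\eta\Big[\frac\alpha2+d+dg(d+0.62\,\alpha)\Big]
\le\frac\alpha4+\eta\Big(\frac12+1.12\,d\Big)=:\bar I .
\end{align*}
The last step uses $g(d+0.62\,\alpha)\le0.62$. Clearly $I_1=4\eta/15\le\bar I$.

The function $D(D+\eta d)/(D+\eta)$ is increasing in $D$ and is at most $D$. Its
value at $D=d$ is $d-d\alpha\eta/(d+\eta)\le d(1-\alpha\eta)$. Hence
\[
J\le\frac d2\Big(1+\frac\eta7-\alpha\eta\Big)+\frac{4\alpha}{63}=:\bar J,
\]
and
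\[
\bar I+\bar J+\bar K\le\frac12-\frac{47\alpha}{252}
+\alpha g\Big(\frac12+0.7\,d+\frac{d^2}2\Big)
+\frac23(1-g)\Big(\alpha+\frac d3\Big).
\]
The right side is affine in $g\in[0,1/(1+d)]$. At $g=0$ it equals
$(182+65\alpha)/252<1$. At $g=1/(1+d)$ it is at most
\[
0.314+0.187\,d+\frac{0.5+0.87\,d-0.64\,d^2}{1+d}
=1-\frac{0.186-0.371\,d+0.453\,d^2}{1+d}.
\]
This is less than $1$, because the last quadratic has negative discriminant. So
\eqref{testA} holds.

For $z>1-g$, \eqref{Dsmall} gives $J\le\frac47\cdot\frac38+\frac4{63}\le0.278=:J_1$.
Then
\[
I_1+J_1+K_1\le0.795+0.138\,\eta<1 .
\]

\smallskip
\emph{The value $q=0$.} Here $I_0\le\alpha/4+\alpha\eta/9=:\bar I$ and
$I_1=\eta/15\le\bar I$. By \eqref{CS}, with $\Sigma=D+(\eta+\alpha z)$,
\[
\frac1\Sigma\Big(D^2+2\eta\zeta D+\frac{\nu+2}3\eta^2\zeta^2\Big)
\le D+\frac{\nu+2}3\,\frac{\eta\zeta^2}{1+z}.
\]
So \eqref{elem} and \eqref{Jplus} give
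\begin{equation}\label{Jzero}
J\le\frac\Lambda2(D+\eta d)+\frac{\alpha^2\eta}{2(1+z)}+\frac{4\alpha}{63}
\le\frac d2+\frac{9d\eta}{14}+\frac{\alpha^2\eta}2+\frac{4\alpha}{63}=:\bar J .
\end{equation}
Hence
\[
\bar I+\bar J+\bar K\le\frac12-\frac{47\alpha}{252}+\frac9{14}\alpha g
+\frac23(1-g)\Big(\alpha+\frac d3\Big).
\]
This is affine in $g\in[0,1]$. It equals $(182+65\alpha)/252$ at $g=0$ and
$(126+115\alpha)/252$ at $g=1$, so \eqref{testA} holds.

For $z>1-g$, by \eqref{omega}, \eqref{Dsmall}, and \eqref{Jzero} we may take
\[
J_1:=\tfrac47\big(\tfrac32\alpha d+\eta d\big)+0.35\,\alpha^2\eta
+\tfrac4{63}\alpha .
\]
The coefficient of $\eta$ in $I_1+J_1+K_1$ is positive, so we may replace $\eta$
by $\alpha$. This gives
\[
I_1+J_1+K_1\le0.519+\tfrac{10}7\alpha(1-\alpha)+0.35\,\alpha^2
\le0.519+0.474<1 .
\]

\smallskip
{\bf 3. The case $d<0$.}
Put $\eps:=-d=\alpha-1$, so that $D=-\theta\eps$. The lower bound in \eqref{K2}
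reads $\eta(1-\zeta)\ge\frac43m\zeta$. Hence
\begin{equation}\label{eps}
\eps=2m\zeta-(1-\zeta)\le2m\zeta\Big(1-\frac2{3\eta}\Big)\le\frac23m\zeta\eta .
\end{equation}
Now use $2m\zeta=\alpha-\zeta$ and $\zeta\ge\alpha/2$. We obtain successively
\begin{equation}\label{eps2}
m\ge\tfrac32\eps,\qquad \zeta\le1-2\eps,\qquad \eps\le\tfrac15,\qquad
\eps\le\tfrac15\eta .
\end{equation}
The same bound in \eqref{K2}, written as $g(2m-\eps)\ge\frac43m$, gives
\begin{equation}\label{glower}
\eta\ge g\ge\tfrac23(1+\eps).
\end{equation}
In particular $\Sigma\ge\frac45(\eta+\alpha z)>0$.

If $z\le1-g$, then $\alpha w/(\eta+\alpha z)\le\alpha+\nu z\le S$. So \eqref{JK}
gives $K^2\le\frac59(1-g)^2$, and we take $\bar K:=\frac34(1-g)$. If $z>1-g$,
then \eqref{Klarge} gives $K^2\le\omega^2(2-\eta)/6$, and we take
$K_1:=0.613-0.204\,\eta$.

We also need a bound on the first term of $J$. Suppose that
$|b_1|\le\theta\eps_1+\zeta/3$. By \eqref{CS} and \eqref{K3},
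\[
\nu wb_1^2\le\nu\eta\Big(\eps_1+\frac\zeta3\Big)^2+\frac{\nu\xi\zeta^2}9
\le\nu\eta\Big(\eps_1+\frac\zeta3\Big)^2+\frac{\alpha z}9 .
\]
By \eqref{eps2}, $\nu(\eps_1+\zeta/3)^2$ is at most $\frac19+\frac{47}{45}\eps$
when $\eps_1=\eps$, and at most $\frac19+\frac59\eps$ when $\eps_1=\frac23\eps$.
Since $\Lambda/(2\Sigma)\le\frac57(\eta+\alpha z)^{-1}$,
\begin{equation}\label{firstterm}
\frac{\Lambda\nu wb_1^2}{2\Sigma}\le
\begin{cases}
0.08+0.75\,\eps,&\eps_1=\eps,\\
0.08+0.4\,\eps,&\eps_1=\frac23\eps .
\end{cases}
\end{equation}

\smallskip
\emph{The value $q=1$.} Here $h=\frac12-g\eps$, and $g\eps\le\eps/\alpha\le1/6$.
Using $\alpha\le B$, \eqref{elem}, and \eqref{glower},
\[
I_0\le\Big(\frac12-g\eps\Big)^2+\frac{g(1+\eps)}2
\le\frac14+\frac g2-\frac{2\eps}9=:\bar I .
\]
Also $I_1\le4/15\le\bar I$. Next, $b_2=-\theta\eps$ and
$-b_1=\theta\eps M/\nu+\zeta/3$. By \eqref{eps},
\[
b_2^2-2m\eta b_1b_2=\theta\eps\,(\theta\eps-2m\eta|b_1|)\le0 .
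\]
So \eqref{firstterm} gives $J\le0.08+0.75\,\eps=:\bar J=:J_1$. By \eqref{eps2}
and \eqref{glower},
\begin{gather*}
\bar I+\bar J+\bar K\le1.08-\frac g4+0.528\,\eps\le0.914+0.362\,\eps<1,\\
I_1+J_1+K_1\le0.843+0.063\,\eta<1 .
\end{gather*}

\smallskip
\emph{The value $q=0$.} Since $0\le\frac13-\frac m2\le\frac13-\frac34\eps$,
\[
I_0\le\frac14+\eta\Big(\frac19-\frac\eps3\Big)=:\bar I,\qquad
I_1=\frac\eta{15}\le\bar I .
\]
Now $M\le\nu-\eta\le\frac23\nu$, so the second line of \eqref{firstterm}
applies. By \eqref{eps}, $b_2=\eta\zeta-\theta\eps>0$. Moreover,
\[
b_2-2m\eta b_1=\frac{\nu+2}3\eta\zeta-\theta\eps\Big(1-\frac{2m\eta M}\nu\Big)
\le\frac{\nu+2}3\eta\zeta,
\]
and
\[
\frac{b_2}\Sigma\le\frac{\zeta(\eta-\theta\eps)}{\eta-\theta\eps+\alpha z}
\le\frac\zeta{1+z}.
\]
We have $\Lambda\zeta^2=\alpha\zeta/\Delta$ and $\alpha\zeta\le1-\eps$. With
\eqref{elem} and $m\ge\frac32\eps$, it follows that
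\[
J\le0.08+0.4\,\eps+\frac{\eta(1-\eps)(1-\frac57\eps)}{2(1+z)} .
\]
Let $\bar J$ be this expression with $z=0$. By \eqref{omega} we may take
$J_1:=0.16+0.35\,\eta$. Using $\eta=g(1+\eps)$ and \eqref{glower},
\begin{gather*}
\bar I+\bar J+\bar K\le1.08+0.4\,\eps-g\Big(\frac5{36}+0.579\,\eps\Big)
\le0.988,\\
I_1+J_1+K_1\le0.773+0.213\,\eta<1 .
\end{gather*}
Thus \eqref{testA} and \eqref{testB} hold in all cases.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(D1). Suppose that $\lambda\ne0$ is an eigenvalue with $\Rea\lambda\ge0$. By
Lemma \ref{energy} and Proposition \ref{normal}, $\int\cR\,dy\le0$. By
\eqref{lower} and Proposition \ref{pos}, $\cR\ge0$ everywhere, and $\cR>0$
wherever $(\phi,Y)\ne0$. Hence $\phi\equiv Y\equiv0$, and so
$\psi\equiv\tau\equiv0$. Equation \eqref{r1} then gives $V\equiv0$. The
eigenfunction is therefore zero, a contradiction.

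(D2). The upstream state is an unstable node of the planar profile equation. Its
unstable manifold is open, and so meets the stable manifold of the downstream
state transversally.

(D3). The outgoing characteristics are the second and third at the downstream
state. So the Lopatinski determinant is nonzero if and only if the left
eigenvector of the first downstream family does not annihilate the jump
$[\mathbf U]$. Let $p=T/v$, and let $c_+$ be the downstream Lagrangian sound
speed. That eigenvector is the functional
\[
\delta p-c_+\delta u=-\frac{p_+}{v_+}\,\delta v
+\frac\Gamma{v_+}(\delta E-u_+\delta u)-c_+\delta u .
\]
The jump conditions for \eqref{moving} give $[u]=[v]<0$ and
$[E]-u_+[u]=-p_-[v]$. The value of the functional on $[\mathbf U]$ is therefore
\[
-[v]\Big(\frac{p_++\Gamma p_-}{v_+}+c_+\Big)>0 .\qedhere
\]
\end{proof}

\begin{remark}
The computation uses $\lambda$ only as a time derivative. Hence, for smooth
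solutions of the linearized integrated evolution equations that decay at
infinity, the quantity
\[
\int\Big(\frac v\sigma|U|^2+|V|^2
+\frac{v\sigma}{e(Q+\sigma^2)}\Big|H+\frac Q\sigma U\Big|^2\Big)\,dx
\]
is nonincreasing in time. This is an explicit Lyapunov functional, given by the
same formula for every Mach number and every admissible viscosity law.
\end{remark}

\appendix

\section{Range of the hypotheses}\label{app}

\subsection{Viscosity laws}
Inverse-power intermolecular forces give $\mu\propto T^q$, with $q=1/2$ for hard
spheres and $q=1$ for Maxwell molecules \cite{CC}. The usual fit for air is
$q\approx0.76$. Sutherland's law $\mu\propto T^{3/2}/(T+T_S)$ has
\[
q(T)=\frac32-\frac T{T+T_S},
\]
so it satisfies (H2) for $T\ge T_S$. For air, $T_S$ is about $110\,$K.

\subsection{Prandtl numbers}
In terms of $\nu=\kappa/(c_v\mu)$, the interval in (H3) is
\[
\gamma\le\nu\le\frac{3\gamma-1}2 .
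\]
Under Stokes' hypothesis $\nu=3\gamma/(4\,{\rm Pr})$, so the left endpoint is
Becker's value ${\rm Pr}=3/4$ \cite{Be}. The following values are taken from
\cite[Appendices A and B]{HLyZ1}.

\begin{center}
\begin{tabular}{|c|c|c|l|}
\hline
$\gamma$ & interval (H3) & Eucken's $\nu$ & measured $\nu$\\
\hline
$5/3$ & $[5/3,\,2]$ & $1.88$ & He $1.80$, Ar $1.87$\\
$7/5$ & $[1.4,\,1.6]$ & $1.43$ & air $1.47$, H$_2$ $1.47$, N$_2$ $1.43$,
O$_2$ $1.43$\\
\hline
\end{tabular}
\end{center}

\noindent
Some other gases listed there, for example CO and CO$_2$, lie below the
interval.

\subsection{Stiffened and dense gases}
Consider the equation of state
\[
p=\frac{RT}{v-v_0}-p_0,\qquad e=c_vT+p_0(v-v_0),
\]
with constants $p_0,v_0\ge0$. Take the viscosity $\mu(T)v/(v-v_0)$ and the
conductivity $\kappa(T)v/(v-v_0)$. In the variables $v-v_0$, $u$, $T$, the
equations of motion are exactly \eqref{NS}--\eqref{laws}. Theorem \ref{main} and
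Corollary \ref{nonlin} therefore hold for these media as well. The case $v_0=0$
is the stiffened gas.

\begin{thebibliography}{HLyZ2}

\bibitem[Be]{Be} R. Becker, \emph{Stosswelle und Detonation}, Z. Physik 8
(1922), 321--362.

\bibitem[CC]{CC} S. Chapman and T. G. Cowling, \emph{The mathematical theory of
non-uniform gases}, 3rd ed., Cambridge University Press, 1970.

\bibitem[Gi]{Gi} D. Gilbarg, \emph{The existence and limit behavior of the
one-dimensional shock layer}, Amer. J. Math. 73 (1951), 256--274.

\bibitem[Go]{Go} J. Goodman, \emph{Nonlinear asymptotic stability of viscous
shock profiles for conservation laws}, Arch. Rational Mech. Anal. 95 (1986),
325--344.

\bibitem[HH]{HH} L. He and F. Huang, \emph{Nonlinear stability of large
amplitude viscous shock wave for general viscous gas}, J. Differential Equations
269 (2020); arXiv:1910.08939.

\bibitem[H]{H} J. Humpherys, \emph{Spectral stability for strong ideal-gas shock
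layers}, preprint (2026), arXiv:2610.22660.

\bibitem[HLaZ]{HLaZ} J. Humpherys, O. Lafitte, and K. Zumbrun, \emph{Stability
of isentropic Navier--Stokes shocks in the high-Mach number limit}, Comm. Math.
Phys. 293 (2010), 1--36.

\bibitem[HLyZ1]{HLyZ1} J. Humpherys, G. Lyng, and K. Zumbrun, \emph{Spectral
stability of ideal-gas shock layers}, Arch. Ration. Mech. Anal. 194 (2009),
1029--1079. Appendices are cited as in arXiv:0712.1299.

\bibitem[HLyZ2]{HLyZ2} J. Humpherys, G. Lyng, and K. Zumbrun,
\emph{Multidimensional stability of large-amplitude Navier--Stokes shocks},
Arch. Ration. Mech. Anal. 226 (2017), 923--973.

\bibitem[HuZ]{HuZ} J. Humpherys and K. Zumbrun, \emph{Spectral stability of
small-amplitude shock profiles for dissipative symmetric hyperbolic--parabolic
systems}, Z. Angew. Math. Phys. 53 (2002), 20--34.

\bibitem[KM]{KM} S. Kawashima and A. Matsumura, \emph{Asymptotic stability of
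traveling wave solutions of systems for one-dimensional gas motion}, Comm. Math.
Phys. 101 (1985), 97--127.

\bibitem[MZ1]{MZ1} C. Mascia and K. Zumbrun, \emph{Pointwise Green function
bounds for shock profiles of systems with real viscosity}, Arch. Ration. Mech.
Anal. 169 (2003), 177--263.

\bibitem[MZ2]{MZ2} C. Mascia and K. Zumbrun, \emph{Stability of large-amplitude
viscous shock profiles of hyperbolic-parabolic systems}, Arch. Ration. Mech.
Anal. 172 (2004), 93--131.

\bibitem[MN]{MN} A. Matsumura and K. Nishihara, \emph{On the stability of
travelling wave solutions of a one-dimensional model system for compressible
viscous gas}, Japan J. Appl. Math. 2 (1985), 17--25.

\bibitem[MW]{MW} A. Matsumura and Y. Wang, \emph{Asymptotic stability of viscous
shock wave for a one-dimensional isentropic model of viscous gas with density
dependent viscosity}, Methods Appl. Anal. 17 (2010), 279--290.

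\bibitem[VY]{VY} A. Vasseur and L. Yao, \emph{Nonlinear stability of viscous
shock wave to one-dimensional compressible isentropic Navier--Stokes equations
with density dependent viscous coefficient}, Commun. Math. Sci. 14 (2016),
2215--2228.

\end{thebibliography}

\end{document}
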